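\documentclass[oneside]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsthm,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cD}{\mathcal D}
\newcommand{\Haus}{\mathcal H^{d-1}}
\newcommand{\refl}{\mathsf R}
\newcommand{\fin}{f^{\rm in}}
\newcommand{\fout}{f^{\rm out}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dive}{div}

\title[Quantum ergodicity for billiards with rough boundary]{Quantum ergodicity for billiards with rough boundary and application to generic convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

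\begin{abstract}
Using semiclassical defect measures, we prove the quantum ergodicity theorem for the Dirichlet Laplacian on every bounded open subset of $\R^d$ whose billiard flow is defined almost everywhere and is ergodic. Nothing else is assumed about the boundary. This covers all ergodic Lipschitz domains, where we also treat the Neumann Laplacian, and all ergodic simply-connected planar domains with boundary of finite length. Earlier results required the boundary to be $C^{1,1}$ or piecewise smooth. The main step is an Egorov theorem in Hilbert--Schmidt norm that holds on an arbitrary bounded open set. As an application, we show that almost all eigenfunctions of a Baire-generic convex planar domain equidistribute, and that nevertheless a subsequence of its Dirichlet eigenfunctions concentrates entirely on one periodic orbit.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

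\subsection{Motivation and outline}

The quantum ergodicity theorem of Shnirelman, Zelditch, and Colin de Verdi\`ere \cite{Sh,Ze,CdV} says that, on a closed manifold with ergodic geodesic flow, almost all Laplace eigenfunctions equidistribute in phase space. It was extended to convex billiards with $C^{1,1}$ boundary by G\'erard and Leichtnam \cite{GL}, and to piecewise-smooth billiards by Zelditch and Zworski \cite{ZZ}; see the recent survey \cite{No}. The statement makes sense much more generally, since the law of reflection only needs a tangent plane, and on a Lipschitz domain almost every trajectory only meets boundary points that have one. To our knowledge, it has remained open whether the theorem holds in this generality, even for convex domains or for $C^1$ domains. The difficulty is that the billiard map can be nowhere differentiable, or discontinuous on a dense set, so that there is no open set of rays on which to apply the usual propagation theorems.

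The paper \cite{LS} computed the high-frequency limits of Helmholtz impedance-to-impedance maps by the following scheme:
\begin{enumerate}
\item[(i)] express the defect measure, on the rays entering and leaving the boundary, in terms of an incoming and an outgoing boundary measure,
\item[(ii)] relate these two boundary measures by a reflection coefficient, and
\item[(iii)] iterate from one reflection to the next.
\end{enumerate}
Steps (i) and (iii) are measure theory and make no use of the differentiability of the flow. Step (ii) rests in \cite{LS} on the identities of Miller \cite{Mi}, which concern smooth boundaries. The present paper shows that, for defect measures of uniformly bounded \emph{operators}, Step (ii) can be carried out at almost every boundary point that has a tangent plane. The scheme then gives quantum ergodicity for every Euclidean Dirichlet billiard whose flow exists and is ergodic.

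The billiard flow is defined in \S\ref{sec:flow}, and the main results are stated in \S\S\ref{sec:egorov}--\ref{sec:generic}. \S\ref{sec:2} draws their consequences for particular classes of domains and discusses related work. \S\ref{sec:3} constructs the defect measures and their incoming and outgoing densities, and \S\ref{sec:4} proves the reflection law. The main results are proved in \S\S\ref{sec:5}--\ref{sec:6}, and the wellposedness results for the flow in \S\ref{sec:7}.

\subsection{Definition of the billiard flow}\label{sec:flow}

Throughout, $\Omega\subset\R^d$, $d\geq2$, is a non-empty bounded open set, $\Gamma:=\partial\Omega$, $T^*\Omega:=\Omega\times\R^d$, and $S^*\Omega:=\Omega\times S^{d-1}$. We write $\mu_L$ for the uniform (Liouville) probability measure on $S^*\Omega$. The operator $P$ is $-\Delta$ on $L^2(\Omega)$ with form domain either $H^1_0(\Omega)$ (the Dirichlet case) or $H^1(\Omega)$ (the Neumann case).

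\begin{definition}[Regular points]\label{def:reg}
A point $q\in\Gamma$ is \emph{regular} if there is a unit vector $n$, unique up to sign, such that
\[
(x-q)\cdot n=o(|x-q|)\quad\text{as } x\to q \text{ with } x\in\Gamma.
\]
Such a normal $n$ is \emph{inward} if $q+sn\in\Omega$ for all small $s>0$. In the Neumann case, we also require of a regular point that $n$ and $-n$ are not both inward.
\end{definition}

Let $\refl_n\xi:=\xi-2(\xi\cdot n)n$. The trajectory of $(x,\xi)\in T^*\Omega$ moves with velocity $\xi$ until it reaches $\Gamma$. If it arrives at a regular point with $\xi\cdot n\neq0$, then it continues with velocity $\refl_n\xi$; otherwise it is not defined any further. The same rule is used backwards in time.

\begin{definition}[The billiard flow]
For $t\in\R$, let $\cD_t$ be the set of $(x,\xi)\in T^*\Omega$ whose trajectory is defined between the times $0$ and $t$, has finitely many reflections there, and is in $\Omega$ at time $t$. Let $\varphi_t:\cD_t\to\cD_{-t}$ be the bijection giving the position and velocity at time $t$.

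The flow is \emph{defined almost everywhere} if $\mu_L(\cD_t\cap S^*\Omega)=1$ for every $t$. It is then \emph{ergodic} if the only elements of $L^2(\mu_L)$ invariant under every $\varphi_t$ are the constants.
\end{definition}

\subsection{Egorov's theorem on an arbitrary open set}\label{sec:egorov}

For $\hbar>0$, let $U(t):=\exp(-it\hbar P/2)$ and $D:=-i\nabla$. For $a\in L^2(T^*\Omega)$, let $\Op_\hbar(a)$ be the operator on $L^2(\Omega)$ with kernel
\[
(2\pi\hbar)^{-d}\int_{\R^d}e^{i(x-\widetilde x)\cdot\xi/\hbar}a(x,\xi)\,d\xi,\qquad x,\widetilde x\in\Omega.
\]
We use the normalised Hilbert--Schmidt inner product $\langle A,A'\rangle_\hbar:=(2\pi\hbar)^d\tr(AA'^*)$ and its norm $\|\cdot\|_\hbar$. By Plancherel's theorem,
\begin{equation}\label{eq:HS}
\|\Op_\hbar(a)\|_\hbar\leq\|a\|_{L^2}.
\end{equation}

\begin{theorem}[Egorov's theorem]\label{th:egorov}
Let $\Omega$ be any bounded open set, with either boundary condition. If $t\in\R$ and $a\in L^2(T^*\Omega)$ vanishes outside $\cD_t$, then
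\[
\lim_{\hbar\to0}\big\|U(t)\Op_\hbar(a)U(-t)-\Op_\hbar(a\circ\varphi_{-t})\big\|_\hbar=0,
\]
where $a\circ\varphi_{-t}$ is extended by zero outside $\cD_{-t}$.
\end{theorem}

\subsubsection*{The heuristic behind Theorem \ref{th:egorov}}
A wave of wavelength $\hbar$ is reflected in a layer of thickness comparable to $\hbar$. After magnification by $\hbar^{-1}$ about a regular point, the boundary looks flat, and a flat boundary conserves every function of $\xi$ that is even under $\refl_n$. For a single solution this is not enough, since its mass may meet $\Gamma$ exactly where $\Gamma$ is not yet flat at scale $\hbar$. A uniformly bounded operator, however, puts a bounded amount of mass in each phase-space cell, so that a small part of the boundary has a small effect. We only follow the momentum of the reflected wave. Its phase, which depends on the shape of $\Gamma$ at all scales between $\hbar$ and $1$, is never needed.

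\subsection{Quantum ergodicity}\label{sec:QE}

We say that \emph{Weyl's law holds} if $P$ has discrete spectrum $k_1^2\leq k_2^2\leq\cdots$, with $k_j\geq0$, and
\begin{equation}\label{eq:weyl}
\#\{j:k_j\leq k\}\sim(2\pi)^{-d}\,|\Omega|\,|B(0,1)|\,k^d\quad\text{as }k\to\infty.
\end{equation}
This is always true in the Dirichlet case, and it is true in the Neumann case if $\Omega$ is Lipschitz; see \cite[\S\S3.2--3.3]{FLW}.

\begin{theorem}[Quantum ergodicity]\label{th:QE}
Let $\Omega$ be a bounded open set whose billiard flow is defined almost everywhere and is ergodic. In the Neumann case, assume also that Weyl's law holds. Let $(\phi_j)$ be any orthonormal basis with $P\phi_j=k_j^2\phi_j$, and extend $\phi_j$ by zero to $\R^d$. Then there is a set $\mathcal J\subset\mathbb N$ of density one such that, as $j\to\infty$ in $\mathcal J$,
\begin{equation}\label{eq:QE}
\big\langle a(x,k_j^{-1}D)\phi_j,\phi_j\big\rangle\to\int_{S^*\Omega}a\,d\mu_L\quad\text{for all }a\in C_c^\infty(\R^{2d}),
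\end{equation}
and $|\phi_j|^2dx$ converges weakly to $|\Omega|^{-1}1_\Omega\,dx$.
\end{theorem}

\subsubsection*{The heuristic behind Theorem \ref{th:QE}}
The usual proof replaces an observable by its time average and then bounds a sum of squares of diagonal matrix elements. Such a sum is controlled by the Hilbert--Schmidt norm, and this norm does not notice that the averaged symbol is only measurable.

\subsection{The behaviour of the eigenfunctions of a generic convex domain}\label{sec:generic}

Let $\mathcal K$ be the set of non-empty bounded open convex subsets of $\R^2$, with the Hausdorff distance between their closures. This is a Baire space.

\begin{theorem}[Generic convex domains]\label{th:generic}
There is a dense $G_\delta$ subset of $\mathcal K$ each of whose elements $\Omega$ has the following properties.
\begin{enumerate}
\item $\Omega$ is $C^1$ and strictly convex, and its billiard flow is ergodic.
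\item The conclusions of Theorem \ref{th:QE} hold for both boundary conditions.
\item There is a sequence of normalised Dirichlet eigenfunctions, with eigenvalues tending to infinity, for which $|\phi|^2dx$ converges weakly to the normalised length measure on a single chord. This chord is orthogonal to $\Gamma$ at both ends, and is thus an orbit of period two.
\end{enumerate}
\end{theorem}

Part (1) follows by a standard category argument from \cite{Kl} and \cite{KMS}. The new statements are Parts (2) and (3).

\subsubsection*{The heuristic behind Theorem \ref{th:generic}}
Part (2) is Theorem \ref{th:QE}. For Part (3), flatten the domain slightly at the two ends of a diameter, so that it carries very accurate bouncing-ball quasimodes. Now stretch it in the transverse direction $e$, leaving a thin strip about the diameter unchanged. The quasi-eigenvalues stay fixed, while each eigenvalue decreases at a speed close to $2\|\partial_e\phi\|^2$. Some eigenvalue must linger near each quasi-eigenvalue, and its eigenfunction then has almost no transverse momentum.

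\subsection{Wellposedness results}

The next two lemmas are of classical type; we give their proofs in \S\ref{sec:7}.

\begin{lem}\label{lem:preserve}
For any $\Omega$ and $t$, the map $\varphi_t:\cD_t\to\cD_{-t}$ preserves $dx\,d\xi$, and its restriction to $|\xi|=1$ preserves $\mu_L$.
\end{lem}

\begin{lem}\label{lem:exist}
The flow is defined almost everywhere if $\Haus(\Gamma)<\infty$ and $\Haus$-almost every point of $\Gamma$ is regular. This holds, with either boundary condition, if $\Omega$ is Lipschitz. It holds in the Dirichlet case if $d=2$ and $\Gamma$ has finite length and finitely many connected components.
\end{lem}

\section{Implications of the main results for Lipschitz, rectifiable, and convex billiards}\label{sec:2}

We record three conclusions and then discuss the related literature.

\medskip
\emph{Conclusion 1: on a bounded Lipschitz domain, in any dimension, ergodicity of the billiard flow implies quantum ergodicity of both the Dirichlet and the Neumann eigenfunctions.}
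\medskip

This is Theorem \ref{th:QE} combined with Lemma \ref{lem:exist}. It includes all convex domains and all $C^1$ domains.

\medskip
\emph{Conclusion 2: the same implication holds for the Dirichlet eigenfunctions of every bounded, finitely-connected planar domain with boundary of finite length.}
\medskip

This follows from the same two results. Cusps, slits, and dense sets of corners are all allowed.

\medskip
\emph{Conclusion 3: most convex planar domains are quantum ergodic, and their exceptional subsequences cannot be removed.}
\medskip

Here ``most'' is in the sense of Theorem \ref{th:generic}. These domains are outside the scope of \cite{GL,ZZ}. Indeed, the curvature of a generic convex curve vanishes almost everywhere \cite{Za}, and a strictly convex curve with this property is not $C^{1,1}$ on any arc. By contrast, a smooth planar table with positive curvature is never ergodic \cite{La}.

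\begin{rem}[Discussion of other literature]\label{rem:lit}\upshape
Reflection of defect measures was established in \cite{GL} for $C^{1,1}$ boundaries, and incoming and outgoing measures were used in \cite{Mi}. Propagation for $C^1$ metrics and $C^2$ boundaries is proved in \cite{BDL}. These results concern individual sequences of solutions. Theorem \ref{th:egorov} is an averaged statement: it gives no rate and does not describe the propagation of singular measures. We also do not treat curved metrics, which are allowed in \cite{ZZ}, or the boundary values of eigenfunctions, which are studied in \cite{GL,HZ,Bu}.

Several of our tools have been used before in other settings. That an operator bound on a mixed state gives a bounded limiting density was exploited for rough potentials in \cite{LP,FLP}; see also \cite{AFFGP}. That a Lipschitz boundary is nearly flat at most places and small scales underlies the spectral asymptotics in \cite{Br,FL}, which involve no propagation over macroscopic times. The passage from Theorem \ref{th:egorov} to Theorem \ref{th:QE} is the argument of \cite{Ze,CdV,ZZ}. Generic convex billiards were studied in \cite{Gru}.

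The use of eigenvalue velocities in Part (3) of Theorem \ref{th:generic} is due to Hassell \cite{Ha}, who showed that almost every stadium has a quantum limit with positive mass on its family of bouncing-ball orbits; see \cite{GH} for a related result on KAM systems. In Theorem \ref{th:generic} the billiard is ergodic and the whole mass lies on one orbit. The bouncing-ball modes of the ellipse used in the proof go back to \cite{KR}.
\end{rem}

\section{Definition and useful properties of defect measures}\label{sec:3}

\subsection{The local geometry and associated notation}

Let $q$ be regular with normal $n$, and let $\epsilon\in(0,1)$. For small $r$, the truncated cone $\{x\in B(q,r):(x-q)\cdot n>\epsilon|x-q|\}$ is connected and misses $\Gamma$. Therefore
\begin{equation}\label{eq:cone}
\text{this cone lies in $\Omega$ if $n$ is inward, and is disjoint from $\Omega$ otherwise.}
\end{equation}

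A \emph{patch} consists of an open ball $\mathcal O$, orthonormal coordinates $x=(x',x_d)$, and a $1$-Lipschitz function $\psi:\R^{d-1}\to\R$ such that
\[
G:=\{x\in\mathcal O:x_d>\psi(x')\}\subset\Omega.
\]
Let $\Gamma_\psi:=\{x\in\mathcal O:x_d=\psi(x')\}$, and let $n(q)$ be its upward unit normal wherever $\psi$ is differentiable. The set $\Gamma_\psi$ need not be contained in $\Gamma$. We call $q\in\Gamma_\psi\cap\Gamma$ \emph{good} if $q$ is regular, $\psi$ is differentiable at $q'$, and $q'$ is a density point of $\{x':x\in\Gamma_\psi\cap\Gamma\}$. Almost every regular point of $\Gamma_\psi\cap\Gamma$ is good. At a good point, each direction tangent to $\Gamma_\psi$ is a limit of directions from $q$ to points of $\Gamma$. The two tangent planes therefore coincide, and $n(q)$ is an inward normal to $\Gamma$.

\begin{lem}\label{lem:patch}
There are countably many patches with the following property. For $\Haus$-almost every regular point $q$, and each inward normal $n$ at $q$, one of these patches has $q$ as a good point and $n(q)=n$.
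\end{lem}

\begin{proof}
Let $e$ range over a countable dense set of unit vectors and $m$ over $\mathbb N$. In coordinates with $e_d=e$, let $F_{e,m}$ be the set of $q\in\Gamma$ such that $q+y\in\Omega$ whenever $y_d>|y'|$ and $|y|<1/m$. Cover $F_{e,m}$ by finitely many open balls $\mathcal O$ of diameter less than $1/m$, each meeting $F_{e,m}$, and for each of them put
\[
\psi(x'):=\inf\big\{q_d+|x'-q'|:q\in F_{e,m}\cap\mathcal O\big\}.
\]
This defines a patch. If $q\in F_{e,m}\cap\mathcal O$, then $\psi(q')\leq q_d$, and equality holds because $q\notin\Omega$; thus $q\in\Gamma_\psi$. Finally, if $q$ is regular with inward normal $n$ and $n\cdot e>\cos(\pi/8)$, then $q\in F_{e,m}$ for large $m$ by \eqref{eq:cone}. It remains to discard, for each patch, the null set of regular points of $\Gamma_\psi\cap\Gamma$ that are not good.
\end{proof}

Let $\Sigma$ be the set of $\rho=(q,n,\xi)$ with $q$ regular, $n$ an inward normal at $q$, and $\xi\cdot n>0$. We give $\Sigma$ the measure
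\[
d\nu:=(\xi\cdot n)\,d\Haus(q)\,d\xi,
\]
where a point with two inward normals is counted twice. By Lemma \ref{lem:patch}, $\nu$ is $\sigma$-finite. Define
\[
\Psi(\rho,s):=
\begin{cases}
(q+s\xi,\ \xi),&0<s<\ell_+(\rho),\\
(q+s\refl_n\xi,\ \refl_n\xi),&-\ell_-(\rho)<s<0,
\end{cases}
\]
where $\ell_\pm(\rho)>0$ are the times taken by these two rays to return to $\Gamma$.

\begin{lem}[Flow boxes]\label{lem:box}
The restrictions of $\Psi$ to $\{s>0\}$ and to $\{s<0\}$ are injective, and each carries $\nu\otimes ds$ to the restriction of $dx\,d\xi$ to its image. The same holds with $d\xi$ replaced throughout by surface measure on $S^{d-1}$.
\end{lem}

\begin{proof}
From $\Psi(\rho,s)$ and the sign of $s$ one recovers $q$ by following the ray to $\Gamma$, and then $n$, $\xi$, and $s$. For fixed $\xi$, the map $(q,s)\mapsto q+s\xi$ on $\Gamma_\psi\times\R$ has Jacobian $|\xi\cdot n(q)|$. The claim for $s>0$ thus follows from the area formula and Lemma \ref{lem:patch}. For $s<0$, first change variable from $\xi$ to $\refl_n\xi$.
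\end{proof}

We use the following decomposition of the flow twice. On the set of points with no reflection in the time interval $(0,\tau)$, the map $\varphi_\tau$ is the shear $(x,\xi)\mapsto(x+\tau\xi,\xi)$. On the set of points with exactly one reflection, it is
\begin{equation}\label{eq:step}
\Psi(\rho,s)\mapsto\Psi(\rho,s+\tau),\qquad s<0<s+\tau.
\end{equation}
We call these two maps and their inverses \emph{elementary steps}. By inserting rational times between successive reflections, we write $\cD_t$ as a countable union of measurable sets, on each of which $\varphi_t$ is a fixed finite composition of elementary steps.

\subsection{Quantisation}

We write $A\approx A'$ if $\|A-A'\|_\hbar\to0$. For $a,a'\in C_c^\infty(T^*\Omega)$, the semiclassical calculus \cite[Chapter 4]{Zw} shows that $\Op_\hbar(a)$ is bounded on $L^2(\Omega)$ uniformly in $\hbar$, and that
\begin{equation}\label{eq:calc}
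\Op_\hbar(a)^*\approx\Op_\hbar(\overline a),\qquad
\Op_\hbar(a)\Op_\hbar(a')\approx\Op_\hbar(aa'),\qquad
\langle\Op_\hbar(a),\Op_\hbar(a')\rangle_\hbar\to\int a\overline{a'}.
\end{equation}
By \eqref{eq:HS} and density, the first and third statements hold for all $a,a'\in L^2(T^*\Omega)$.

If an operator $K$ on $L^2(\R^d)$ has a smooth kernel supported in a product of two balls of radius $r$, then its trace norm satisfies
\begin{equation}\label{eq:trace}
\|K\|_{\rm tr}\leq C_r\|K(\cdot,\cdot)\|_{C^{2d}}.
\end{equation}
Indeed, for a suitable cutoff $\chi$, $K$ is the product of the Hilbert--Schmidt operators $\chi(1-\Delta)^{-d}$ and $(1-\Delta)^dK$.

\subsection{Semiclassical defect measures}

From here to the end of \S\ref{sec:4}, we fix $a_0\in C_c^\infty(T^*\Omega)$ and put
\[
\gamma(t):=U(t)\Op_\hbar(a_0)U(-t).
\]
Then, uniformly in $t$ and $\hbar$,
\begin{equation}\label{eq:gamma}
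\|\gamma(t)\|_{L^2\to L^2}\leq C_0,\qquad\|\gamma(t)\|_\hbar\leq\|a_0\|_{L^2}.
\end{equation}
If $A$ has its kernel in $C_c^\infty(\Omega\times\Omega)$, then $P$ acts on either side of $A$ as $-\Delta$, and
\begin{equation}\label{eq:heis}
\frac{d}{dt}\tr\big(A\gamma(t)\big)=\tr\Big(\frac{i\hbar}2[-\Delta,A]\,\gamma(t)\Big).
\end{equation}

\begin{lem}[Existence of defect measures]\label{lem:defect}
Every sequence $\hbar\to0$ has a subsequence along which
\begin{equation}\label{eq:defect}
(2\pi\hbar)^d\tr\big(\Op_\hbar(a)\gamma(t)\big)\to\int af_t\,dx\,d\xi\quad\text{for all }t\in\R\text{ and }a\in L^2(T^*\Omega),
\end{equation}
where $t\mapsto f_t\in L^2(T^*\Omega)$ is weakly continuous, $f_0=a_0$, and $|f_t|\leq C_0$. For all $t,\tau\in\R$,
\begin{equation}\label{eq:free}
f_{t+\tau}(x+\tau\xi,\xi)=f_t(x,\xi)\quad\text{for almost every $(x,\xi)$ with }[x,x+\tau\xi]\subset\Omega.
\end{equation}
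\end{lem}

\begin{proof}
The left-hand side of \eqref{eq:defect} is bounded by $\|a\|_{L^2}\|a_0\|_{L^2}$. Let $a\in C_c^\infty(T^*\Omega)$, and let $\chi\in C_c^\infty(\Omega)$ equal one near the projection of $\supp a$. Then $A:=\Op_\hbar(a)\chi$ has its kernel in $C_c^\infty(\Omega\times\Omega)$, and
\[
A\approx\Op_\hbar(a),\qquad\frac{i\hbar}2[-\Delta,A]\approx\Op_\hbar(\xi\cdot\nabla_xa).
\]
By \eqref{eq:heis}, the Arzel\`a--Ascoli theorem, and a diagonal argument, we obtain \eqref{eq:defect} with $f_t$ weakly continuous and
\[
\frac d{dt}\int af_t=\int(\xi\cdot\nabla_xa)f_t.
\]
If $a$ is supported in the open set where $[x,x+\tau\xi]\subset\Omega$, it follows that $\int a(x-s\xi,\xi)f_{t+s}$ is constant for $s$ between $0$ and $\tau$. This is \eqref{eq:free}.

By \eqref{eq:calc}, $f_0=a_0$. For $a,a'\in C_c^\infty(T^*\Omega)$, \eqref{eq:calc} and \eqref{eq:gamma} give
\[
\Big|\int aa'f_t\Big|=\lim\,(2\pi\hbar)^d\big|\tr\big(\Op_\hbar(a)\Op_\hbar(a')\gamma(t)\big)\big|\leq C_0\|a\|_{L^2}\|a'\|_{L^2},
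\]
and hence $|f_t|\leq C_0$ almost everywhere.
\end{proof}

We fix such a subsequence and a jointly measurable version of $f_t(x,\xi)$. The next lemma is the counterpart of the description of the interior measure by incoming and outgoing measures in \cite[\S3]{LS}.

\begin{lem}[Incoming and outgoing densities]\label{lem:inout}
There exist $\fin,\fout\in L^\infty(\R\times\Sigma)$ such that, for every $t$ and almost every $(\rho,s)$,
\begin{equation}\label{eq:inout}
f_t\big(\Psi(\rho,s)\big)=
\begin{cases}
\fout(t-s,\rho),&0<s<\ell_+(\rho),\\
\fin(t-s,\rho),&-\ell_-(\rho)<s<0.
\end{cases}
\end{equation}
\end{lem}

\begin{proof}
By Lemma \ref{lem:box}, $g_t(\tau,\rho):=f_t(\Psi(\rho,t-\tau))$ is well defined almost everywhere on the set $\{0<t-\tau<\ell_+(\rho)\}$. By \eqref{eq:free}, any two of the functions $g_t$ agree almost everywhere on their common domain. The domains with $t$ rational cover $\R\times\Sigma$, and we define $\fout$ by gluing the corresponding $g_t$. The construction of $\fin$ is the same.
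\end{proof}

\section{Invariance properties of the defect measures at the boundary}\label{sec:4}

In this section we fix a patch. Functions are extended by zero to $\R^d$, and an operator on $L^2$ of a subset of $\R^d$ is extended by zero on the orthogonal complement.

\subsection{The blow-up at a good point}

For $q\in\Gamma_\psi$ we use the variable $y=(x-q)/\hbar$ and the associated unitary rescaling of $L^2(\R^d)$. This turns $\hbar^2P$ into the Dirichlet or Neumann Laplacian $P^q_\hbar$ on $\Omega^q_\hbar:=(\Omega-q)/\hbar$. It turns $\gamma(t)$ into an operator $\gamma^q(t)$ of norm at most $C_0$ that satisfies
\begin{equation}\label{eq:fast}
\gamma^q(t+\hbar s)=V_\hbar(s)\gamma^q(t)V_\hbar(-s),\qquad V_\hbar(s):=\exp(-isP_\hbar^q/2).
\end{equation}
The function $\psi$ becomes $\psi^q_\hbar(y'):=(\psi(q'+\hbar y')-\psi(q'))/\hbar$.

\begin{lem}\label{lem:blow}
Let $q$ be good, let $\HH:=\{y:y\cdot n(q)>0\}$, and let $P^q$ be the Laplacian on $\HH$ with the same boundary condition as $P$. With $V(s):=\exp(-isP^q/2)$,
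\[
V_\hbar(s)g\to V(s)g\ \text{ in }L^2(\R^d)\quad\text{for all }g\in L^2(\HH)\text{ and }s\in\R.
\]
\end{lem}

\begin{proof}
Let $Q_\hbar:=(P^q_\hbar+1)^{-1}$ and $Q:=(P^q+1)^{-1}$. We first show that $Q_\hbar g\to Qg$. By density we can assume that $g\in C_c^\infty(\HH)$. By \eqref{eq:cone}, each compact subset of $\HH$ lies in $\Omega_\hbar^q$ for small $\hbar$. The function $u_\hbar:=Q_\hbar g$ satisfies
\begin{equation}\label{eq:energy}
\|u_\hbar\|^2_{H^1(\Omega^q_\hbar)}=\langle g,u_\hbar\rangle.
\end{equation}
The zero extensions of $(u_\hbar,\nabla u_\hbar)$ are therefore bounded in $L^2(\R^d)$. Pass to a subsequence along which they converge weakly. On $\HH$ the limit is $(u,\nabla u)$, where $u\in H^1(\HH)$ and $(1-\Delta)u=g$. We claim that $u=Qg$.

In the Neumann case $-n(q)$ is not inward, so that $1_{\Omega_\hbar^q}\to1_\HH$ almost everywhere by \eqref{eq:cone}, and the weak limit vanishes outside $\HH$. We can then pass to the limit in the weak formulation, tested against any element of $C_c^\infty(\R^d)$, and the claim follows.

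In the Dirichlet case, $\widetilde u_\hbar(y):=u_\hbar(y',y_d+\psi_\hbar^q(y'))$ is bounded in $H^1(\R^d)$. Since $\psi^q_\hbar(y')\to\nabla\psi(q')\cdot y'$ locally uniformly, $\widetilde u_\hbar$ converges weakly in $H^1(\{y_d>0\})$ to $u(y',y_d+\nabla\psi(q')\cdot y')$. The traces on $\{y_d=0\}$ then converge in $L^2_{\rm loc}$. The trace of $\widetilde u_\hbar$ vanishes almost everywhere on
\[
\big\{y':q+\hbar(y',\psi^q_\hbar(y'))\in\Gamma\big\},
\]
because $u_\hbar$ is an $H^1$ limit of elements of $C_c^\infty(\Omega^q_\hbar)$. Since $q'$ is a density point, the indicator function of this set tends to one in $L^1_{\rm loc}$. Thus $u\in H^1_0(\HH)$, and the claim follows again.

By \eqref{eq:energy}, $\|u_\hbar\|^2_{H^1(\Omega^q_\hbar)}\to\langle g,Qg\rangle=\|Qg\|^2_{H^1(\HH)}$. Together with the weak convergence on $\HH$, this gives $Q_\hbar g\to Qg$ in $L^2(\R^d)$.

The operators $Q_\hbar$ and $Q$ have spectrum in $[0,1]$, and $Q$ preserves $L^2(\HH)$. Hence $F(Q_\hbar)g\to F(Q)g$ for $g\in L^2(\HH)$ and every polynomial $F$, and so for every $F\in C([0,1])$. Taking $F(\lambda)=\lambda\exp(-is(\lambda^{-1}-1)/2)$, we get $V_\hbar(s)Q_\hbar g\to V(s)Qg$, and therefore $V_\hbar(s)Qg\to V(s)Qg$. The range of $Q$ is dense in $L^2(\HH)$, which completes the proof.
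\end{proof}

\subsection{The reflection law}

\begin{prop}\label{prop:reflect}
$\fin=\fout$ almost everywhere on $\R\times\Sigma$.
\end{prop}

\begin{proof}
\emph{Step 1: the flux through $\Gamma_\psi$.}
If $n(q)$ exists and $\xi\cdot n(q)\neq0$, then $q+s\xi\in G$ for small $s$ with the sign of $\xi\cdot n(q)$. The proof of Lemma \ref{lem:inout}, applied to these segments, gives a bounded function $f^G$ on $\R\times\Gamma_\psi\times\R^d$ such that
\[
f_t(q+s\xi,\xi)=f^G(t-s,q,\xi)
\]
almost everywhere, as long as the segment stays in $G$. At good points, for $n=n(q)$ and $\xi\cdot n>0$, we have $f^G(t,q,\xi)=\fout(t,q,n,\xi)$ and $f^G(t,q,\refl_n\xi)=\fin(t,q,n,\xi)$ almost everywhere. By Lemma \ref{lem:patch}, it is enough to prove that
\begin{equation}\label{eq:goal}
f^G(t,q,\xi)=f^G(t,q,\refl_{n(q)}\xi)\quad\text{for almost every $(t,q,\xi)$ with $q$ good.}
\end{equation}

Fix $\beta\in C_c^\infty(\R)$, $M\in\mathbb N$, $\kappa\in C_c^\infty(B(0,M))$, and $b\in C_c^\infty(\mathcal O)$. Write $\|\kappa\|:=\|\kappa\|_{C^{2d+2}}$ and $\alpha(\xi):=\int\kappa(y)e^{-iy\cdot\xi}dy$, so that $\alpha(D)$ is convolution with $\kappa$. Put
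\[
J_\kappa(q):=\int_\R\int_{\R^d}\beta(t)\,\alpha(\xi)\,\big(\xi\cdot n(q)\big)\,f^G(t,q,\xi)\,d\xi\,dt.
\]
Then $|J_\kappa|\leq C\|\kappa\|$. Here and below, $C$ may depend on $\beta$, $M$, and $C_0$, but not on $\kappa$, $b$, $q$, or the parameter $L$ introduced in Step 3.

For fixed $\xi\neq0$, the area formula shows that almost every line parallel to $\xi$ meets $\Gamma_\psi$ in finitely many points, at each of which $n(q)$ exists and $\xi\cdot n(q)\neq0$. On each interval in which such a line meets $G$, $f_t(x+s\xi,\xi)$ is a function of $t-s$. Integrating by parts on these intervals, and using the area formula again, we obtain
\begin{equation}\label{eq:green}
\int_\R\int_{G\times\R^d}\big(\beta'b+\beta\,\xi\cdot\nabla b\big)\,\alpha\,f_t\,dx\,d\xi\,dt=-\int_{\Gamma_\psi}b\,J_\kappa\,d\Haus.
\end{equation}

\emph{Step 2: the flux as a commutator.}
Let $z(x):=x_d-\psi(x')$, which is $\sqrt2$-Lipschitz. Fix $\zeta\in C_c^\infty(B(0,1))$ with integral one, and let $\theta$ be the convolution of $1_{\{z>3\hbar\}}$ with $\hbar^{-d}\zeta(\cdot/\hbar)$. Then $\theta=0$ for $z\leq\hbar$ and $\theta=1$ for $z\geq5\hbar$. Let
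\[
A:=\theta\,\alpha(\hbar D)\,\theta.
\]
For small $\hbar$, the kernel of $bA$ is in $C_c^\infty(G\times G)$. Moreover,
\begin{equation}\label{eq:bulk}
bA\approx\Op_\hbar(1_Gb\alpha),\qquad
\frac{i\hbar}2[-\Delta,b]A=\Big(\nabla b\cdot\hbar D-\frac{i\hbar}2\Delta b\Big)A\approx\Op_\hbar\big(1_G(\xi\cdot\nabla b)\alpha\big).
\end{equation}
To see this, observe that all the kernels involved are $O(\hbar^{-d})$ and supported in $|x-\widetilde x|\leq M\hbar$. Apart from the term containing $\Delta b$, which has an extra factor $\hbar$, the kernels on the two sides agree unless $0\leq z(x)\leq(5+2M)\hbar$. This layer has volume $O(\hbar)$ in $\supp b$.

Apply \eqref{eq:heis} to $bA$, multiply by $(2\pi\hbar)^d\beta(t)$, and integrate by parts in $t$. By \eqref{eq:bulk}, \eqref{eq:defect}, and \eqref{eq:green},
\begin{equation}\label{eq:flux}
\int_{\Gamma_\psi}b\,J_\kappa\,d\Haus=\lim_{\hbar\to0}\,(2\pi\hbar)^d\int_\R\beta(t)\tr\Big(b\,\frac{i\hbar}2[-\Delta,A]\,\gamma(t)\Big)dt.
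\end{equation}

\emph{Step 3: localisation at the scale of the wavelength.}
Fix $w_0\in C_c^\infty(\R^{d-1})$ with integral one. For $L\geq1$ let $w(y'):=L^{1-d}w_0(y'/L)$, so that
\[
\hbar^{1-d}\int_{\R^{d-1}}w\Big(\frac{x'-q'}\hbar\Big)dq'=1.
\]
Insert this identity in \eqref{eq:flux}, and rescale about $q=(q',\psi(q'))$. The expression under the limit becomes
\begin{equation}\label{eq:scaled}
(2\pi)^d\int_{\R^{d-1}}\int_\R\beta(t)\tr\big(b(q+\hbar\,\cdot)\,w\,E^q_\hbar[\kappa]\,\gamma^q(t)\big)\,dt\,dq',
\end{equation}
where
\[
E^q_\hbar[\kappa]:=\frac i2\big[-\Delta,\theta^q_\hbar\alpha(D)\theta^q_\hbar\big],\qquad\theta_\hbar^q:=\zeta*1_{\{y_d>\psi_\hbar^q(y')+3\}}.
\]
Since $\alpha(D)$ commutes with $\Delta$, the kernel of $E_\hbar^q[\kappa]$ is supported where
\[
|y-\widetilde y|\leq M\quad\text{and}\quad1\leq y_d-\psi^q_\hbar(y')\leq5+2M.
\]
For fixed $L$, the kernels of $wE^q_\hbar[\kappa]$ thus have their supports in a fixed compact set, and their derivatives of each order are bounded uniformly in $q$ and $\hbar$. In particular, the integrand in \eqref{eq:scaled} is uniformly bounded, and it vanishes unless $q$ is within $O(\hbar)$ of $\supp b$.

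If $\psi$ is differentiable at $q'$, then $\theta^q_\hbar$ converges in $C^\infty_{\rm loc}$ to a function $\theta^q$ of $y\cdot n(q)$, which vanishes near $\{y\cdot n(q)\leq0\}$ and equals one for $y\cdot n(q)\geq5$. Let $E^q[\kappa]$ be the corresponding commutator. By \eqref{eq:trace}, $b(q+\hbar\,\cdot)wE^q_\hbar[\kappa]\to b(q)wE^q[\kappa]$ in trace norm. Define a seminorm on trace-class operators by
\[
N_q(K):=\limsup_{\hbar\to0}\Big|\int_\R\beta(t)\tr\big(K\gamma^q(t)\big)dt\Big|,\qquad\text{so that}\quad N_q(K)\leq C\|K\|_{\rm tr}.
\]
By \eqref{eq:flux}, \eqref{eq:scaled}, and Fatou's lemma,
\begin{equation}\label{eq:fatou}
\Big|\int_{\Gamma_\psi}b\,J_\kappa\,d\Haus\Big|\leq(2\pi)^d\int_{\R^{d-1}}|b(q)|\,N_q\big(wE^q[\kappa]\big)\,dq'.
\end{equation}
The support in $y$ of the kernel of $wE^q[\kappa]$ is covered by $CL^{d-1}$ unit balls, and the kernel has $C^{2d}$ norm at most $CL^{1-d}\|\kappa\|$. A partition of unity and \eqref{eq:trace} give
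\begin{equation}\label{eq:crude}
N_q\big(wE^q[\kappa]\big)\leq C\|\kappa\|.
\end{equation}

\emph{Step 4: even symbols.}
We claim that, if $q$ is good, $n=n(q)$, and $\kappa\circ\refl_n=\kappa$, then
\begin{equation}\label{eq:even}
N_q\big(wE^q[\kappa]\big)\leq CL^{-1}\|\kappa\|.
\end{equation}
Let $\iota=-1$ in the Dirichlet case and $\iota=1$ in the Neumann case. On $\HH\times\HH$ consider the kernels
\[
T_0(y,\widetilde y):=\kappa(y-\widetilde y)+\iota\,\kappa(y-\refl_n\widetilde y),\qquad
T(y,\widetilde y):=\theta^q(y)\kappa(y-\widetilde y)\theta^q(\widetilde y)-T_0(y,\widetilde y).
\]
Because $\kappa$ is even, the formula for $T_0$ is multiplied by $\iota$ when either variable is reflected. Hence $T_0$, and also $T$, satisfy the boundary condition on $\partial\HH$ in each variable. In addition $(\Delta_y-\Delta_{\widetilde y})T_0=0$, and $T$ vanishes unless $|y-\widetilde y|\leq M$ and $y\cdot n\leq5+M$.

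Let $\widetilde w(y):=w\big((y-(y\cdot n)n)'\big)$, so that $\partial_n\widetilde w=0$, and let $K$ be the operator on $L^2(\HH)$ with kernel $\widetilde w(y)T(y,\widetilde y)$. This kernel is smooth up to the boundary, has bounded support, and satisfies the boundary condition in each variable. Thus $K$, $P^qK$, and $KP^q$ are of trace class, and
\[
\frac i2[P^q,K]-wE^q[\kappa]=(\widetilde w-w)E^q[\kappa]-\frac i2\big(2\nabla\widetilde w\cdot\nabla+\Delta\widetilde w\big)T.
\]
On the slab $|y\cdot n|\leq C$, the functions $\widetilde w-w$ and $\nabla\widetilde w$ are $O(L^{-d})$, as are all their derivatives. The kernel on the right-hand side is the restriction to $\HH\times\HH$ of a smooth function, and its support in $y$ is covered by $CL^{d-1}$ unit balls. Arguing as for \eqref{eq:crude}, we find
\begin{equation}\label{eq:almost}
\Big\|\frac i2[P^q,K]-wE^q[\kappa]\Big\|_{\rm tr}\leq CL^{-1}\|\kappa\|.
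\end{equation}

Fix $s\in\R$. By Lemma \ref{lem:blow}, $V_\hbar(-s)KV_\hbar(s)\to V(-s)KV(s)$ in trace norm; this is immediate for operators of rank one on $L^2(\HH)$, and follows for $K$ by approximation. Using \eqref{eq:fast}, we deduce that
\[
\int\beta(t)\tr\big((V(-s)KV(s)-K)\gamma^q(t)\big)dt=\int\big(\beta(t-\hbar s)-\beta(t)\big)\tr\big(K\gamma^q(t)\big)dt+o(1),
\]
which tends to zero. That is, $N_q(V(-s)KV(s)-K)=0$. As $s\to0$,
\[
s^{-1}\big(V(-s)KV(s)-K\big)\to\frac i2[P^q,K]
\]
in trace norm. Hence $N_q([P^q,K])=0$, and \eqref{eq:even} follows from \eqref{eq:almost}.

\emph{Step 5: conclusion.}
Now let $\kappa$ be arbitrary. At each good point, split $\kappa$ into its even and odd parts with respect to $\refl_{n(q)}$, and apply \eqref{eq:even} to the first and \eqref{eq:crude} to the second. At the other points use \eqref{eq:crude}. Inserting these bounds in \eqref{eq:fatou} and letting $L\to\infty$, we obtain
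\[
\Big|\int_{\Gamma_\psi}b\,J_\kappa\,d\Haus\Big|\leq C\int_{\Gamma_\psi}|b|\,e_\kappa\,d\Haus,\qquad
e_\kappa(q):=\begin{cases}\|\kappa-\kappa\circ\refl_{n(q)}\|&\text{if $q$ is good},\\ \|\kappa\|&\text{otherwise.}\end{cases}
\]
Since $b$ is arbitrary, $|J_\kappa|\leq Ce_\kappa$ almost everywhere. Both sides are continuous in $\kappa$ for the norm $\|\cdot\|$. By using a countable dense set of $\kappa$ for each $M$, we can therefore take the exceptional null set to be independent of $\kappa$ and $M$.

At almost every good point, then, $J_\kappa(q)=0$ for every even $\kappa\in C_c^\infty(\R^d)$. Let $F(\xi):=\int\beta(t)f^G(t,q,\xi)dt$. Applying this to the even part of an arbitrary $\kappa$ gives
\[
\int_{\R^d}\alpha(\xi)\,(\xi\cdot n)\big(F(\xi)-F(\refl_n\xi)\big)d\xi=0.
\]
The functions $\alpha$ are dense in the Schwartz space, so that $F=F\circ\refl_n$ almost everywhere. Letting $\beta$ range over a countable set that is dense in $L^1(\R)$, we obtain \eqref{eq:goal}.
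\end{proof}

\section{Proof of the results on general open sets, i.e., Theorems \ref{th:egorov} and \ref{th:QE}}\label{sec:5}

\subsection{Propagation through finitely many reflections: proof of Theorem \ref{th:egorov}}

\begin{proof}
Let $a_0\in C_c^\infty(T^*\Omega)$, and let $f_t$ be given by Lemma \ref{lem:defect}. For all $t$ and $\tau$, the identity $f_{t+\tau}\circ\varphi_\tau=f_t$ holds almost everywhere on the domain of each elementary step. For the shear this is \eqref{eq:free}. For the step \eqref{eq:step}, Lemma \ref{lem:inout} and Proposition \ref{prop:reflect} give
\[
f_{t+\tau}\big(\Psi(\rho,s+\tau)\big)=\fout(t-s,\rho)=\fin(t-s,\rho)=f_t\big(\Psi(\rho,s)\big)
\]
for almost every $(\rho,s)$. Elementary steps preserve null sets by Lemma \ref{lem:box}, so that we can compose them. We conclude that $f_t=a_0\circ\varphi_{-t}$ almost everywhere on $\cD_{-t}$.

This function does not depend on the subsequence. Therefore, by \eqref{eq:calc} and \eqref{eq:defect}, for every $g\in L^2(T^*\Omega)$ vanishing outside $\cD_{-t}$,
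\begin{equation}\label{eq:weak}
\lim_{\hbar\to0}\big\langle U(t)\Op_\hbar(a_0)U(-t),\Op_\hbar(g)\big\rangle_\hbar=\int_{\cD_{-t}}(a_0\circ\varphi_{-t})\,\overline g.
\end{equation}
By \eqref{eq:HS} and Lemma \ref{lem:preserve}, \eqref{eq:weak} extends to all $a_0\in L^2(T^*\Omega)$. Take $a_0=a$ and $g=a\circ\varphi_{-t}$. The two operators in \eqref{eq:weak} then have $\|\cdot\|_\hbar$ norm at most $\|a\|_{L^2}$, and their inner product tends to $\|a\|^2_{L^2}$. Their difference thus tends to zero.
\end{proof}

\subsection{Proof of Theorem \ref{th:QE}}

Given $0<\delta<1$, let $I:=(1,1+\delta]$, $\Pi:=1_I(\hbar\sqrt P)$, and $p(x,\xi):=1_I(|\xi|)\in L^2(T^*\Omega)$.

\begin{lem}\label{lem:proj}
For all $g\in L^2(T^*\Omega)$, $\Pi\Op_\hbar(g)\approx\Op_\hbar(pg)$. If Weyl's law holds, then $\Pi\approx\Op_\hbar(p)$.
\end{lem}

\begin{proof}
For the first claim we can assume, by density, that $g\in C_c^\infty(T^*\Omega)$ and that $|\xi|\notin\{1,1+\delta\}$ on $\supp g$. The function $v_\xi(x):=g(x,\xi)e^{ix\cdot\xi/\hbar}$ satisfies $\|(\hbar^2P-|\xi|^2)v_\xi\|_{L^2}=O(\hbar)$. By Plancherel's theorem and the spectral theorem,
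\[
\|\Pi\Op_\hbar(g)-\Op_\hbar(pg)\|_\hbar^2\leq\int\big\|\big(\Pi-1_I(|\xi|)\big)v_\xi\big\|_{L^2}^2\,d\xi=O(\hbar^2).
\]

Weyl's law gives $\|\Pi\|_\hbar\to\|p\|_{L^2}$. Let $g\in C_c^\infty(T^*\Omega)$, and let $\widetilde g\in C_c^\infty(T^*\Omega)$ be real and equal to one on $\supp g$. By \eqref{eq:calc} and the first claim,
\[
\langle\Pi,\Op_\hbar(g)\rangle_\hbar=\langle\Pi,\Op_\hbar(g)\Op_\hbar(\widetilde g)^*\rangle_\hbar+o(1)=\langle\Pi\Op_\hbar(\widetilde g),\Op_\hbar(g)\rangle_\hbar+o(1)\to\int p\overline g.
\]
By density this limit also holds for $g=p$, and the second claim follows by expanding $\|\Pi-\Op_\hbar(p)\|_\hbar^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:QE}]
Let $a\in C_c^\infty(T^*\Omega)$, let $m(r):=\int a(x,r\xi)\,d\mu_L$, and put
\[
a_T:=\frac1T\int_0^Ta\circ\varphi_{-t}\,dt,\qquad A_T:=\frac1T\int_0^TU(t)\Op_\hbar(a)U(-t)\,dt.
\]
Rescaling the velocity shows that each $\cD_t$ has full measure in $T^*\Omega$. By Theorem \ref{th:egorov} and dominated convergence, $A_T\approx\Op_\hbar(a_T)$. The operators $A_T$ and $\Op_\hbar(a)$ have the same diagonal entries in the basis $(\phi_j)$. Hence, by Lemma \ref{lem:proj},
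\[
(2\pi\hbar)^d\sum_{\hbar k_j\in I}\big|\langle\Op_\hbar(a)\phi_j,\phi_j\rangle-m(1)\big|^2\leq\|\Pi A_T-m(1)\Pi\|_\hbar^2\to\int p\,|a_T-m(1)|^2.
\]
By the mean ergodic theorem on each shell $|\xi|=r$, the right-hand side tends, as $T\to\infty$, to $\int p\,|m(|\xi|)-m(1)|^2\leq C\delta^2\int p$.

If $\hbar k_j\in I$, then $\Op_{1/k_j}(a)=\Op_\hbar\big(a(x,\xi/(\hbar k_j))\big)$ differs from $\Op_\hbar(a)$ by $O(\delta)$ in operator norm. Summing over the windows $(1+\delta)^i<k_j\leq(1+\delta)^{i+1}$, using \eqref{eq:weyl}, and letting $\delta\to0$, we find that
\[
\lim_{k\to\infty}k^{-d}\sum_{0<k_j\leq k}\Big|\langle\Op_{1/k_j}(a)\phi_j,\phi_j\rangle-\int a\,d\mu_L\Big|^2=0.
\]
Chebyshev's inequality and a diagonal argument now give a set $\mathcal J$ of density one along which \eqref{eq:QE} holds for all $a$ in a countable dense subset of $C_c^\infty(T^*\Omega)$. Any defect measure of $(\phi_j)_{j\in\mathcal J}$ on $\R^{2d}$ is non-negative, has mass at most one, and restricts to $\mu_L$ on $T^*\Omega$. It therefore equals $\mu_L$, which proves \eqref{eq:QE}. Any weak limit of $|\phi_j|^2dx$ along $\mathcal J$ is a probability measure that dominates the projection of $\mu_L$, and so equals it.
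\end{proof}

\section{Proof of the result on convex domains, i.e., Theorem \ref{th:generic}}\label{sec:6}

\subsection{Ergodicity: proof of Parts (1) and (2)}

We use two known results. The $C^1$, strictly convex domains contain a dense $G_\delta$ subset of $\mathcal K$ \cite{Kl}. For each $N\geq3$, the $N$-gons with ergodic billiard flow are dense in the space of $N$-gons \cite{KMS}; in particular, ergodic domains are dense in $\mathcal K$.

\begin{proof}
By Lemma \ref{lem:exist}, the flow is defined almost everywhere for each $\Omega\in\mathcal K$. For $a\in C_c(\R^2\times S^1)$ and $T>0$, let
\[
\mathcal V_{a,T}(\Omega):=\int\Big|\frac1T\int_0^Ta\circ\varphi_t\,dt-\int a\,d\mu_L\Big|^2d\mu_L.
\]
This function is continuous on $\mathcal K$. Indeed, let $\Omega_i\to\Omega$. For almost every $(x,\xi)\in S^*\Omega$, the trajectory is defined for all times in $\Omega$ and in every $\Omega_i$ containing $x$. The first reflection points converge, $q_i\to q$. The normals converge too, since a limit of supporting lines is a supporting line, and $\Omega$ has only one at $q$. By induction on the number of reflections, the positions and velocities converge at all but finitely many times in $[0,T]$, and dominated convergence applies.

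Let $(a_l)$ be a dense sequence in $C_c(\R^2\times S^1)$. By the mean ergodic theorem, the set of ergodic domains is $\bigcap_{l,m}\bigcup_{T>0}\{\mathcal V_{a_l,T}<1/m\}$. It is therefore a dense $G_\delta$ set. This proves Part (1), and Part (2) follows from Theorem \ref{th:QE}.
\end{proof}

\subsection{Concentration on one orbit: proof of Part (3)}

In this subsection all eigenfunctions are real, normalised in $L^2$, and satisfy the Dirichlet condition. An eigenfunction $\phi$ of $\Omega\in\mathcal K$, with eigenvalue $\lambda$, belongs to $H^2(\Omega)$ \cite[Theorem 3.2.1.2]{Gri}. For a smooth vector field $Z$, integrate the divergence of $2(Z\cdot\nabla\phi)\nabla\phi-(|\nabla\phi|^2-\lambda\phi^2)Z$, and use that $|\nabla\phi|^2-\lambda\phi^2=\frac12\Delta\phi^2$. This gives Rellich's identity
\begin{equation}\label{eq:rellich}
\mathcal R_\phi(Z):=2\sum_{i,j}\int_\Omega\partial_iZ_j\,\partial_i\phi\,\partial_j\phi-\frac12\int_\Omega(\Delta\dive Z)\,\phi^2=-\int_\Gamma(Z\cdot n)\,|\partial_n\phi|^2\,d\mathcal H^1,
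\end{equation}
with $n$ the inward normal. If $B(0,r_0)\subset\Omega$, then $-x\cdot n\geq r_0$, and the choice $Z=x$ shows that
\begin{equation}\label{eq:rbound}
\int_\Gamma|\partial_n\phi|^2\,d\mathcal H^1\leq\frac{2\lambda}{r_0},\qquad|\mathcal R_\phi(Z)|\leq\frac{2\lambda}{r_0}\sup_\Gamma|Z|.
\end{equation}

\begin{lem}[Bouncing-ball modes]\label{lem:ellipse}
Let $\mathcal E$ be a non-circular ellipse centred at the origin, with its minor axis on $\{x_1=0\}$. There are eigenfunctions $v_i$ of $\mathcal E$, with eigenvalues $\Lambda_i\to\infty$, such that $\|v_i\|_{H^1(\mathcal E\cap\{|x_1|>\delta\})}\to0$ for every $\delta>0$.
\end{lem}

\begin{proof}
Use elliptic coordinates $x_1+ix_2=c\cosh(r+i\vartheta)$, in which $\mathcal E$ is given by $|r|<r_1$. For $k\geq1$, let $\Theta$ be the periodic ground state of $-\partial_\vartheta^2+c^2k^2\cos^2\vartheta$. It is even, and its eigenvalue $\mu(k)$ is continuous in $k$ and $O(k)$. By Agmon's estimate, the proportion of its $L^2$ norm in $\{|\cos\vartheta|>\epsilon\}$ is $O(k^{-\infty})$ for each $\epsilon>0$.

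Let $Y$ be the even solution of $Y''+(c^2k^2\cosh^2r-\mu(k))Y=0$ with $Y(0)=1$. The number of its zeros in $(0,r_1)$ tends to infinity with $k$, so that $Y(r_1)=0$ for a sequence of values $k\to\infty$. The product $Y(r)\Theta(\vartheta)$ is invariant under $(r,\vartheta)\mapsto(-r,-\vartheta)$ and is bounded near the foci. For these $k$ it therefore defines an eigenfunction with eigenvalue $k^2$. The area element $c^2(\cosh^2r-\cos^2\vartheta)$ is bounded, and is bounded below where $|\cos\vartheta|\leq1/2$. After normalisation, the $L^2$ norm in $\{|x_1|>\delta/2\}$ is thus $O(k^{-\infty})$. Caccioppoli's inequality gives the same bound for the gradient in $\{|x_1|>\delta\}$.
\end{proof}

For $m\in\mathbb N$, let $\mathcal U_m$ be the set of $\Omega\in\mathcal K$ for which there are an eigenvalue $\lambda>m$ and a unit vector $e$ such that
\[
\|\partial_e\phi\|_{L^2}^2<\lambda/m\quad\text{for every eigenfunction $\phi$ with eigenvalue $\lambda$.}
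\]

\begin{lem}\label{lem:Um}
$\mathcal U_m$ is open and dense in $\mathcal K$.
\end{lem}

\begin{proof}
Let $\Omega_i\to\Omega$ in $\mathcal K$, and take the origin in $\Omega$. Then $(1-\epsilon_i)\Omega\subset\Omega_i\subset(1+\epsilon_i)\Omega$ with $\epsilon_i\to0$. Hence the $j$th eigenvalues converge. Any sequence of corresponding eigenfunctions has a subsequence converging weakly in $H^1(\R^2)$ to an eigenfunction of $\Omega$, and the convergence is strong because the norms converge. It follows that $\mathcal U_m$ is open.

For density, it is enough to approximate a smooth domain $\Omega_0$ with positive curvature. Choose coordinates in which a diameter of $\Omega_0$ has endpoints $(0,\pm\ell)$, so that $\Omega_0\subset\{|x_2|<\ell\}$. Let $\mathcal E$ be an ellipse as in Lemma \ref{lem:ellipse}, with semi-minor axis slightly less than $\ell$ and a very large major axis. Then $\Omega_1:=\Omega_0\cap\mathcal E$ is as close to $\Omega_0$ as we wish. Fix $r_0>0$ with $B(0,2r_0)\subset\Omega_1$. Then fix $0<\delta\leq r_0/(6m)$ so small that $\Omega_1$ and $\mathcal E$ coincide in the strip $|x_1|\leq\delta$.

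Let $\eta\in C^\infty(\R)$ have bounded derivative, vanish on $[-\delta,\delta]$, and satisfy $|\eta(x_1)-x_1|\leq2\delta$. Put
\[
F_s(x):=(x_1+s\eta(x_1),x_2),\qquad\Omega^s:=F_s(\Omega_1),\qquad Z_s:=(\partial_sF_s)\circ F_s^{-1}.
\]
If $s_0>0$ is small enough, the following hold for $0\leq s\leq s_0$. The domains $F_s(\Omega_0)$ and $F_s(\mathcal E)$ have positive curvature, so that their intersection $\Omega^s$ is convex. It contains $B(0,r_0)$ and coincides with $\mathcal E$ in the strip $|x_1|\leq\delta$. Finally, $|Z_s-x_1e_1|\leq3\delta$ on $\overline{\Omega^s}$. Since $s_0$ can be arbitrarily small, it suffices to show that some $\Omega^s$ belongs to $\mathcal U_m$. Suppose that none does.

Pulling back by $F_s$, we obtain forms on $H^1_0(\Omega_1)$ that are analytic in $s$. The ordered eigenvalues $\lambda_j(s)$ are Lipschitz, and the spectrum consists of countably many analytic branches \cite[Chapter VII]{Ka}. Outside a countable set of $s$, two branches that meet are identical. At such $s$, first-order perturbation theory gives
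\[
\lambda_j'(s)=-\mathcal R_\phi(Z_s)\quad\text{for every eigenfunction $\phi$ of $\Omega^s$ with eigenvalue }\lambda_j(s),
\]
the right-hand side being the derivative of the pulled-back Rayleigh quotient. If $\lambda_j(s)>m$, then our assumption lets us choose $\phi$ with $\mathcal R_\phi(x_1e_1)=2\|\partial_1\phi\|^2_{L^2}\geq2\lambda_j(s)/m$. By \eqref{eq:rbound},
\begin{equation}\label{eq:speed}
\lambda_j'(s)\leq-\Big(\frac2m-\frac{6\delta}{r_0}\Big)\lambda_j(s)\leq-\frac{\lambda_j(s)}m.
\end{equation}

Let $\chi\in C_c^\infty(-\delta,\delta)$ equal one near zero. The function $\chi(x_1)v_i$ lies in the domain of the Dirichlet Laplacian of every $\Omega^s$. By Lemma \ref{lem:ellipse}, its norm tends to one and $\|(\Delta+\Lambda_i)\chi v_i\|_{L^2}\to0$. There are therefore $\epsilon_i\to0$ such that every $\Omega^s$ has an eigenvalue in $(\Lambda_i-\epsilon_i,\Lambda_i+\epsilon_i)$.

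For large $i$, \eqref{eq:speed} shows that each $\lambda_j(s)$ lies in this interval for a set of $s$ of measure at most $4m\epsilon_i/\Lambda_i$. Only $O(\Lambda_i)$ indices $j$ can occur, since all the $\Omega^s$ lie in a fixed square. Hence $s_0=O(\epsilon_i)$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:generic}, Part (3)]
By Lemma \ref{lem:Um} and Baire's theorem, it is enough to consider a $C^1$, strictly convex domain $\Omega\in\bigcap_m\mathcal U_m$. After passing to a subsequence and rotating the coordinates, we have eigenfunctions $\phi$ with eigenvalues $\hbar^{-2}\to\infty$ and $\|\hbar\partial_1\phi\|_{L^2}\to0$. By \eqref{eq:rbound}, we can also assume that $\phi^2dx$ converges weakly to a probability measure $\mathfrak m$, and that $|\hbar\partial_n\phi|^2d\mathcal H^1$ converges weakly to a finite measure $\mathfrak f$ on $\Gamma$.

Since $|\hbar\nabla\phi|^2-\phi^2=\frac12\hbar^2\Delta\phi^2$, the measures $|\hbar\partial_2\phi|^2dx$ also converge to $\mathfrak m$. The normal is continuous, so that \eqref{eq:rellich} gives, in the limit,
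\[
2\int\partial_2Z_2\,d\mathfrak m=-\int_\Gamma Z\cdot n\,d\mathfrak f\quad\text{for all smooth }Z.
\]
Taking $Z_2=0$, we find that $n_1\mathfrak f=0$. By strict convexity, $\mathfrak f=c_+\delta_{q_+}+c_-\delta_{q_-}$, where $q_\pm$ are the highest and lowest points of $\Gamma$. Thus
\[
2\int\partial_2Z_2\,d\mathfrak m=c_+Z_2(q_+)-c_-Z_2(q_-).
\]
The choices $Z_2=1$, $x_2$, and $x_1$ show in turn that $c_+=c_-$, that $c_+\neq0$, and that the chord $[q_-,q_+]$ is vertical. This chord is then orthogonal to $\Gamma$ at both ends. Every smooth function $g$ is of the form $\partial_2Z_2$, and hence
\[
\int g\,d\mathfrak m=\frac{c_+}2\int_{[q_-,q_+]}g\,d\mathcal H^1.
\]
Therefore $\mathfrak m$ is the normalised length measure on the chord.
\end{proof}

\section{The wellposedness results, i.e., proof of Lemmas \ref{lem:preserve} and \ref{lem:exist}}\label{sec:7}

\begin{proof}[Proof of Lemma \ref{lem:preserve}]
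The shear preserves both measures, and so does the step \eqref{eq:step}, by Lemma \ref{lem:box}. The map $\varphi_t$ is injective, and on each set of a countable partition of $\cD_t$ it is a finite composition of elementary steps. It thus preserves both measures.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:exist}]
Fix $\xi\in S^{d-1}$, and let $\pi$ be the orthogonal projection onto $\xi^\perp$. The points of $\Gamma$ that are not regular have null image under $\pi$. So do the regular points with $\xi\cdot n=0$. Indeed, given $\epsilon>0$, these lie in the increasing union over $m$ of the sets
\[
X_m:=\big\{q\in\Gamma:|\pi(\Gamma\cap B(q,r))|\leq\epsilon r^{d-1}\text{ for all }r<1/m\big\},
\]
and the definition of Hausdorff measure shows that $\pi(X_m)$ has outer measure at most $C_d\,\epsilon\,\Haus(\Gamma)$. Consequently, almost every point of $S^*\Omega$ lies in the images of both halves of $\Psi$.

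Restrict $\Sigma$ to $|\xi|=1$; it then has finite measure. The billiard map $\mathsf b$, defined by
\[
\Psi(\rho,s)=\Psi\big(\mathsf b\rho,\,s-\ell_+(\rho)\big),\qquad0<s<\ell_+(\rho),
\]
is a bijection of $\Sigma$ modulo null sets. It preserves $\nu$: for measurable $X\subset\Sigma$, Lemma \ref{lem:box} shows that $\nu(X)$ and $\nu(\mathsf b^{-1}X)$ both equal the integral of the reciprocal of the chord length over the points of $S^*\Omega$ whose next reflection is in $X$. Since $\ell_+>0$, Poincar\'e's recurrence theorem gives $\sum_{i\geq0}\ell_+(\mathsf b^{\pm i}\rho)=\infty$ almost everywhere. Almost every trajectory is therefore defined for all times, with finitely many reflections in each bounded interval. On each chord, only countably many starting points are on $\Gamma$ at a given time $t$. Hence $\mu_L(\cD_t\cap S^*\Omega)=1$.

If $\Omega$ is Lipschitz, the hypotheses hold by Rademacher's theorem, and each regular point has exactly one inward normal.

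Finally, let $d=2$, and let $\Gamma$ have finite length and finitely many components. We can ignore the components that are points. The others are continua of finite length, and so are rectifiable \cite[\S3.2]{Fa}. Thus, at almost every $q\in\Gamma$, there is a unit vector $n$ such that, for every $\epsilon>0$,
\[
\mathcal H^1\big(\{x\in\Gamma\cap B(q,r):|(x-q)\cdot n|>\epsilon|x-q|\}\big)=o(r);
\]
see \cite[Chapter 15]{Ma}. Suppose that there were points $x_i\to q$ of $\Gamma$ with $|(x_i-q)\cdot n|>4\epsilon|x_i-q|$. The ball $B(x_i,\epsilon|x_i-q|)$ would lie in $B(q,2|x_i-q|)\cap\{|(x-q)\cdot n|>\epsilon|x-q|\}$, and by connectedness it would contain a part of $\Gamma$ of length at least $\epsilon|x_i-q|$ for large $i$. This contradicts the last display. Hence $(x-q)\cdot n=o(|x-q|)$ on $\Gamma$. Since $q$ is not isolated, $n$ is unique up to sign, and $q$ is regular.
\end{proof}

\begin{thebibliography}{AFFGP}

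\bibitem[AFFGP]{AFFGP} L. Ambrosio, A. Figalli, G. Friesecke, J. Giannoulis, and T. Paul, \emph{Semiclassical limit of quantum dynamics with rough potentials and well-posedness of transport equations with measure initial data}, Comm. Pure Appl. Math. 64 (2011).

\bibitem[Br]{Br} R. M. Brown, \emph{The trace of the heat kernel in Lipschitz domains}, Trans. Amer. Math. Soc. 339 (1993).

\bibitem[Bu]{Bu} N. Burq, \emph{Quantum ergodicity of boundary values of eigenfunctions: a control theory approach}, Canad. Math. Bull. 48 (2005).

\bibitem[BDL]{BDL} N. Burq, B. Dehman, and J. Le Rousseau, \emph{Measure and continuous vector field at a boundary I, II}, preprints (2024).

\bibitem[CdV]{CdV} Y. Colin de Verdi\`ere, \emph{Ergodicit\'e et fonctions propres du laplacien}, Comm. Math. Phys. 102 (1985).

\bibitem[Fa]{Fa} K. J. Falconer, \emph{The geometry of fractal sets}, Cambridge University Press, 1985.

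\bibitem[FLP]{FLP} A. Figalli, M. Ligab\`o, and T. Paul, \emph{Semiclassical limit for mixed states with singular and rough potentials}, Indiana Univ. Math. J. 61 (2012).

\bibitem[FLW]{FLW} R. L. Frank, A. Laptev, and T. Weidl, \emph{Schr\"odinger operators: eigenvalues and Lieb--Thirring inequalities}, Cambridge University Press, 2023.

\bibitem[FL]{FL} R. L. Frank and S. Larson, \emph{Riesz means asymptotics for Dirichlet and Neumann Laplacians on Lipschitz domains}, Invent. Math. (2025); arXiv:2407.11808.

\bibitem[GL]{GL} P. G\'erard and \'E. Leichtnam, \emph{Ergodic properties of eigenfunctions for the Dirichlet problem}, Duke Math. J. 71 (1993).

\bibitem[GH]{GH} S. Gomes and A. Hassell, \emph{Semiclassical scarring on tori in KAM Hamiltonian systems}, J. Eur. Math. Soc. 24 (2022).

\bibitem[Gri]{Gri} P. Grisvard, \emph{Elliptic problems in nonsmooth domains}, Pitman, 1985.

\bibitem[Gru]{Gru} P. M. Gruber, \emph{Convex billiards}, Geom. Dedicata 33 (1990).

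\bibitem[Ha]{Ha} A. Hassell, \emph{Ergodic billiards that are not quantum unique ergodic}, with an appendix by A. Hassell and L. Hillairet, Ann. of Math. 171 (2010).

\bibitem[HZ]{HZ} A. Hassell and S. Zelditch, \emph{Quantum ergodicity of boundary values of eigenfunctions}, Comm. Math. Phys. 248 (2004).

\bibitem[Ka]{Ka} T. Kato, \emph{Perturbation theory for linear operators}, second edition, Springer, 1976.

\bibitem[KR]{KR} J. B. Keller and S. I. Rubinow, \emph{Asymptotic solution of eigenvalue problems}, Ann. Physics 9 (1960).

\bibitem[KMS]{KMS} S. Kerckhoff, H. Masur, and J. Smillie, \emph{Ergodicity of billiard flows and quadratic differentials}, Ann. of Math. 124 (1986).

\bibitem[Kl]{Kl} V. Klee, \emph{Some new results on smoothness and rotundity in normed linear spaces}, Math. Ann. 139 (1959).

\bibitem[LS]{LS} D. Lafontaine and E. A. Spence, \emph{Sharp bounds on Helmholtz impedance-to-impedance maps and application to overlapping domain decomposition}, arXiv:2211.14659.

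\bibitem[La]{La} V. F. Lazutkin, \emph{The existence of caustics for a billiard problem in a convex domain}, Math. USSR Izv. 7 (1973).

\bibitem[LP]{LP} P.-L. Lions and T. Paul, \emph{Sur les mesures de Wigner}, Rev. Mat. Iberoamericana 9 (1993).

\bibitem[Ma]{Ma} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.

\bibitem[Mi]{Mi} L. Miller, \emph{Refraction of high-frequency waves density by sharp interfaces and semiclassical measures at the boundary}, J. Math. Pures Appl. 79 (2000).

\bibitem[No]{No} S. Nonnenmacher, \emph{Quantum ergodicity and semiclassical measures: mathematical results}, arXiv:2606.12098.

\bibitem[Sh]{Sh} A. I. Shnirelman, \emph{Ergodic properties of eigenfunctions}, Uspekhi Mat. Nauk 29 (1974).

\bibitem[Za]{Za} T. Zamfirescu, \emph{The curvature of most convex surfaces vanishes almost everywhere}, Math. Z. 174 (1980).

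\bibitem[Ze]{Ze} S. Zelditch, \emph{Uniform distribution of eigenfunctions on compact hyperbolic surfaces}, Duke Math. J. 55 (1987).

\bibitem[ZZ]{ZZ} S. Zelditch and M. Zworski, \emph{Ergodicity of eigenfunctions for ergodic billiards}, Comm. Math. Phys. 175 (1996).

\bibitem[Zw]{Zw} M. Zworski, \emph{Semiclassical analysis}, American Mathematical Society, 2012.

\end{thebibliography}

\end{document}
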